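\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\renewcommand\Pr{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cp{\operatorname{cap}}
\newcommand\supp{\operatorname{supp}}
\newcommand\cC{\mathcal{C}}
\newcommand\cE{\mathcal{E}}
\newcommand\one{\mathbf{1}}
\newcommand\lr{\leftrightarrow}
\newcommand\dd{\mathrm{d}}
\newcommand\dto{\overset{\mathrm{d}}{\to}}

\begin{document}
\title{Asymptotic normality of the giant component\\ on high-dimensional tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider bond percolation with edge probability $(1+\eps)p_c$ on the $n$-vertex discrete torus in a fixed high dimension. We prove that whenever $\eps\to0$ and $\eps^3n\to\infty$, the size of the largest component is asymptotically normal, with mean of order $\eps n$ and variance of order $n/\eps$, while all other components have $O(\eps^{-2}\log^6(\eps^3n))$ vertices. Thus the central limit theorem known for $G(n,p)$ and for the configuration model holds on a lattice, all the way down to the scaling window. The same proof covers the hypercube and other transitive graphs. Its main ingredient, which replaces the analysis of an exploration process, is a zero-free disc for a moment generating function. This holds on every finite graph, and near criticality its radius has the order required for a sharp result.
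\end{abstract}

\section{Introduction and results}\label{sec_intro}

Given a graph $G$ on $n$ vertices, let $G[p]$ be the random subgraph in which each edge is present (`open') independently with probability $p$, and let $L_1\ge L_2\ge\cdots$ be the numbers of vertices in its components. For the complete graph, with $p=(1+\eps)/n$, Pittel and Wormald~\cite{PW} proved that $L_1$ is asymptotically normal, with mean about $2\eps n$ and variance about $2n/\eps$, whenever $\eps\to0$ and $\eps^3n\to\infty$. The second condition cannot be weakened, since $L_1$ is not concentrated inside the scaling window $\eps=O(n^{-1/3})$. Bollob\'as and Riordan~\cite{BR} gave a proof by following an exploration process, and Riordan~\cite{R} carried this out for the configuration model, and hence for percolation on a random regular graph.

These proofs work because, at each step, the unexplored part of the graph is a random graph described by a few numbers. On a fixed graph with non-trivial geometry there is no such description. The transition is nonetheless expected to look the same on all `high-dimensional' graphs, the basic example being the torus $(\ZZ/\ell\ZZ)^d$ with $d$ fixed and large. In this paper we prove the central limit theorem in this setting, throughout the weakly supercritical range.

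We first recall what is known. Borgs, Chayes, van der Hofstad, Slade and Spencer~\cite{B1,B2} studied transitive graphs satisfying a triangle condition, including these tori. They showed that $L_1$ has order $n^{2/3}$ in a window around a suitably defined critical point, and that above it $L_1=O(\eps n)$ in probability. The window contains the critical probability of $\ZZ^d$~\cite{HH,HMS}, and Blanc-Renaudie and Nachmias~\cite{BN} recently found the scaling limit inside it. Above the window, van der Hofstad and Nachmias~\cite{HN} proved a law of large numbers for $L_1$ on the hypercube and some other graphs of growing degree. Their method does not apply to tori of fixed dimension, and the open problems in~\cite[Section 8]{HN} include both the giant component of the torus and a central limit theorem for the hypercube. For lattice boxes with $p>p_c$ \emph{fixed}, asymptotic normality is classical; see Penrose~\cite{Pen}. Quantitative results on $\ZZ^d$ just above $p_c$ are very recent; see Gu, Hutchcroft and Li~\cite{GHL}. We know of no earlier result on the fluctuations of $L_1$ on a torus that reaches the window.

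\medskip
Let $G$ be a vertex-transitive graph of degree $r$, with vertex set $V$ of size $n$. We write $\cC_x$ for the component containing $x$, and set $\tau_s(x,y)=\Pr_s(x\lr y)$ and $\chi_s=\E_s|\cC_x|$, where the subscript is the edge probability. Functions on $V\times V$ are treated as matrices. Given $p_c\le1/2$, put $\tau=\tau_{p_c}$ and $\chi=\chi_{p_c}$.

For a constant $A\ge1$, we call $(G,p_c)$ \emph{$A$-mean-field} if $rp_c\le A$ and there is a symmetric matrix $g$, invariant under a transitive group of automorphisms and with $g\ge\tau$ entrywise, such that
\begin{align}
 \tau(x,y)&\ge n^{-2/3}/A &&\text{for all $x,y$},\label{a1}\\
 g^3(x,y)&\le A &&\text{for all $x,y$},\label{a2}\\
 \max_{V}g\mu&\le A\max_{\supp\mu}g\mu &&\text{for all non-zero $\mu:V\to[0,\infty)$}.\label{a3}
\end{align}
Here \eqref{a1} is a `plateau' lower bound, \eqref{a2} is a triangle condition with no smallness requirement, and \eqref{a3} is a weak maximum principle. These assumptions involve only the two-point function at $p_c$. Throughout, we write
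\[
 p=(1+\eps)p_c\quad\text{and}\quad \La=\eps^3n,
\]
and $\Phi$ is the standard normal distribution function. Our main result is the following.

\begin{theorem}\label{th_main}
For every $A$ there are positive constants $\eps_0,\La_0,c,C$ with the following property. If $(G,p_c)$ is $A$-mean-field, $0<\eps\le\eps_0$ and $\La\ge\La_0$, then the largest component of $G[p]$ satisfies
\[
 c\eps n\le\E L_1\le C\eps n,\qquad cn/\eps\le\Var L_1\le Cn/\eps,
\]
and
\begin{equation}\label{BE}
 \sup_{u\in\mathbb R}\left|\Pr\left(\frac{L_1-\E L_1}{\sqrt{\Var L_1}}\le u\right)-\Phi(u)\right|\le \frac{C(\log\La)^{24}}{\sqrt\La}.
\end{equation}
\end{theorem}

The proof requires control of the remaining components. Let
\[
 N(k)=\sum_{i\ge2}L_i\one(L_i\ge k).
\]

\begin{theorem}\label{th_other}
Under the assumptions of Theorem~\ref{th_main}, for all $\la\ge1$ we have
\[
 \E N(\la\eps^{-2})\le C\eps n\exp(-c\la^{1/6}).
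\]
In particular, $\Pr(L_2\ge\la\eps^{-2})\le C\La\exp(-c\la^{1/6})$.
\end{theorem}

Normality comes from a result that needs neither symmetry nor any assumption on the geometry. By a \emph{cut-off} we mean a smooth function $\varphi:[0,\infty)\to[0,1]$ that vanishes on $[0,1/4]$ and is constant on $[1,\infty)$.

\begin{theorem}\label{th_zero}
Let $\varphi$ be a cut-off and let $A\ge1$. In an arbitrary graph on $n$ vertices, let each edge $e$ be open independently with probability $p_e$, where $\sum_{e\ni x}p_e\le A$ for all $x$. Let $k\ge4$ and $M\ge k^{-1/2}$ be such that $\E\min\{1,|\cC_x|/k\}\le M$ for all $x$, and set
\[
 Z=\sum_x\varphi(|\cC_x|/k).
\]
Then $\E e^{tZ}\ne0$ for all complex $t$ with $|t|\le t_0=c/(kM)^2$, where $c>0$ depends only on $A$ and $\varphi$. In this disc, $\psi(t)=\log\E e^{tZ}$ satisfies $|\psi'(t)|\le60nM$.
\end{theorem}

To see why this is the bound we need, take $k=\eps^{-2}$ and $M=O(\eps)$. Then $t_0$ has order $\eps^2$, so the $j$th cumulant of $Z$ is $O(n\eps^{3-2j})$. On the scale $\sqrt{n/\eps}$ this is $O(\La^{1-j/2})$, which for $j\ge3$ is small exactly when we are above the window.

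\subsection{Applications and extensions}

By a \emph{high-dimensional torus} we mean $(\ZZ/\ell\ZZ)^d$, with $d$ fixed and $\ell\to\infty$, in one of two cases: nearest-neighbour edges and $d\ge11$, or $d>6$ and edges between all pairs at distance at most $R$, for a large enough constant $R$. In both cases $p_c$ is the critical probability of the corresponding infinite lattice.

Our second family is that of van der Hofstad and Nachmias. Here $p_c$ is defined by $\chi=n^{1/3}/10$. Let $P_i$ be the $i$-step transition matrix of the non-backtracking random walk. A sequence of transitive graphs satisfies the \emph{random walk conditions} if $r\to\infty$ and there is an integer $t=t(n)\ge1$ with $t=o(n^{1/3})$ such that, uniformly over all matrix entries,
\begin{equation}\label{rw}
 \frac{P_t+P_{t+1}}2\le\frac{1+o(1)}n,\qquad (p_c(r-1))^t\to1,\qquad \Bigl(\sum_{i=0}^tP_i\Bigr)^3=O(1).
\end{equation}
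These follow from the hypotheses of~\cite[Theorem 1.3]{HN}; to get $t=o(n^{1/3})$, sum condition (3) there over $y$. As shown in~\cite{HN}, those hypotheses hold for the hypercube, for products of a fixed number of large complete graphs, and for transitive expanders with degree at least $c\log n$ and girth at least $c\log_{r-1}n$.

\begin{corollary}\label{cor}
Let $G=G_n$ be a high-dimensional torus, or satisfy the random walk conditions. If $\eps\to0$ and $\eps^3n\to\infty$, then in $G[(1+\eps)p_c]$ we have
\[
 \E L_1=\Theta(\eps n),\qquad\Var L_1=\Theta(n/\eps),\qquad \frac{L_1-\E L_1}{\sqrt{\Var L_1}}\dto N(0,1),
\]
and $L_2=O(\eps^{-2}\log^6(\eps^3n))$ with probability tending to $1$.
\end{corollary}

In particular, this answers the first problem in~\cite[Section 8]{HN}. Unlike~\cite{PW,R}, we do not identify the constants in the mean and the variance, and we have not optimized the powers of $\log\La$.

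Several ideas below come from earlier work. The induction proving Theorem~\ref{th_zero} is modelled on Dobrushin's~\cite{Dob} for polymer models (see also~\cite{SS}), and deducing normality from an absence of zeros is a familiar step (see, e.g.,~\cite{LPRS}). The new point is that the induction closes near criticality, where the sum over components is far too large to be bounded term by term. For Theorem~\ref{th_other} we count the edges along which a component touches the giant, as in Hutchcroft~\cite{H23} and Diskin, Easo, Radhakrishnan, Sudakov and Tassion~\cite{DERST}. We bound this number from below using only critical quantities, in the spirit of Duminil-Copin and Tassion~\cite{DT}. The bound involves a capacity; a different capacity for high-dimensional percolation is studied in~\cite{ASS}.

We prove Theorem~\ref{th_zero} in Section~\ref{sec_zero}, and collect estimates at $p_c$ in Section~\ref{sec_crit}. Section~\ref{sec_cap} shows that large components of $G[p]$ have large capacity. Theorems~\ref{th_other} and~\ref{th_main} are proved in Sections~\ref{sec_other} and~\ref{sec_giant}, and Corollary~\ref{cor} in Section~\ref{sec_ex}. We use Russo's formula and the Harris, BK and tree-graph inequalities freely; see~\cite{Grim}.

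\section{A zero-free disc}\label{sec_zero}

\begin{proof}[Proof of Theorem~\ref{th_zero}]
Put $F(a)=a\varphi(a/k)$. Then $Z$ is the sum of $F(|\cC|)$ over all components $\cC$, and isolated vertices contribute nothing. Joining two components of sizes $a$ and $b$ changes $Z$ by
\[
 \Delta(a,b)=F(a+b)-F(a)-F(b)=\int_0^a\!\!\int_0^bF''(u+v)\,\dd v\,\dd u.
\]
Now $F''$ is $O(1/k)$, and vanishes on $[k,\infty)$. Hence, for some $D=D(\varphi)\ge1$,
\begin{equation}\label{Delta}
 |\Delta(a,b)|\le D\min\{a,k\}\min\{1,b/k\}.
\end{equation}
Also, $\Delta(a,b)$ does not depend on $b$ once $b\ge k$, and is zero if $a,b\ge k$. Take $c=1/(120e^2AD)$, and fix $t$ with $|t|\le t_0$. Since $M^2\ge1/k$, we have $D|t|k\le1$.

For a set $E$ of edges, let $\Pr_E$ be the measure in which all edges outside $E$ are closed, and let $\Psi(E)=\E_Ee^{tZ}$. By monotonicity, the assumption on $M$ holds under every $\Pr_E$. We show by induction on $|E|$ that
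\begin{equation}\label{ind}
 \Psi(E)\ne0\quad\text{and}\quad\left|\frac{\Psi(E)}{\Psi(E\setminus\{e\})}-1\right|\le\frac{p_e}{2Ak}\quad\text{for all $e\in E$}.
\end{equation}
This holds for $E=\emptyset$, as $\Psi(\emptyset)=1$.

Suppose that \eqref{ind} holds for $E$ and all its subsets, and write $\langle Y\rangle_E=\E_E(Ye^{tZ})/\Psi(E)$. For a set $S$ of vertices, let $E-S$ consist of the edges of $E$ with no end in $S$. Deleting the other edges one at a time, and using $|\log(1+z)|\le2|z|$ for $|z|\le1/2$, we see that $\Psi(E-S)/\Psi(E)$ has a logarithm of modulus at most $|S|/k$. Since $|tF(|S|)|\le|S|/k$, we may write
\[
 e^{tF(|S|)}\,\Psi(E-S)/\Psi(E)=e^{\zeta(S)}\quad\text{with}\quad|\zeta(S)|\le2|S|/k.
\]
If $Y$ depends only on the edges in $E-S$, then independence gives
\begin{equation}\label{markov}
 \langle\one(\cC_y=S)Y\rangle_E=\Pr_E(\cC_y=S)\,e^{\zeta(S)}\langle Y\rangle_{E-S}.
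\end{equation}

We have no useful bound on $e^{\zeta(S)}$ when $S$ is large. Instead, we use $\langle1\rangle_E=1$ to express the total contribution of the large sets in terms of the small ones:
\[
 \langle\one(|\cC_y|\ge k)\rangle_E=\Pr_E(|\cC_y|\ge k)+\sum_{|S|<k}\Pr_E(\cC_y=S)\bigl(1-e^{\zeta(S)}\bigr).
\]
For $|S|<k$ we have $|1-e^{\zeta(S)}|\le7|S|/k$, so the right-hand side has modulus at most $7M$. Let $f$ be any complex function that is constant on $[k,\infty)$ and satisfies $|f(b)|\le\min\{1,b/k\}$. Using \eqref{markov} for the components of size less than $k$, we obtain
\begin{equation}\label{tilted}
 |\langle f(|\cC_y|)\rangle_E|\le7M+e^2M\le15M.
\end{equation}
The same bound holds for every subset of $E$.

Now let $e=xy\notin E$. Then
\[
 \frac{\Psi(E\cup\{e\})}{\Psi(E)}-1=p_e\Bigl\langle\bigl(e^{t\Delta(|\cC_x|,|\cC_y|)}-1\bigr)\one(y\notin\cC_x)\Bigr\rangle_E.
\]
Consider first the terms with $\cC_x=S$, where $|S|<k$ and $y\notin S$. By \eqref{Delta}, the function $b\mapsto e^{t\Delta(|S|,b)}-1$ has modulus at most $2D|t||S|\min\{1,b/k\}$, and it is constant for $b\ge k$. Applying \eqref{markov}, and then \eqref{tilted} for $E-S$, these terms contribute at most
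\[
 \sum_{|S|<k}\Pr_E(\cC_x=S)\cdot e^2\cdot2D|t||S|\cdot15M\le30e^2D|t|kM^2
\]
to the modulus of the bracket. The terms with $|\cC_y|<k\le|\cC_x|$ obey the same bound: exchange $x$ and $y$, and multiply the function by $\one(b\ge k)$. All other terms vanish. Since $60e^2D|t|kM^2\le1/(2Ak)$ and $p_e/(2Ak)<1$, this completes the induction.

Finally, $\psi'(t)=\sum_y\langle\varphi(|\cC_y|/k)\rangle$ and $\varphi(u)\le\min\{1,4u\}$, so \eqref{tilted} gives $|\psi'(t)|\le60nM$.
\end{proof}

By Cauchy's estimates, in the setting of Theorem~\ref{th_zero} we have
\begin{equation}\label{cauchy}
 |\psi''(t)|=O(nM/t_0)\quad\text{and}\quad|\psi'''(t)|=O(nM/t_0^2)\quad\text{for $|t|\le t_0/2$}.
\end{equation}
From now on we fix a non-decreasing cut-off $\varphi$ that is $0$ on $[0,1/2]$ and $1$ on $[1,\infty)$.

\section{Estimates at the critical point}\label{sec_crit}

Until the end of Section~\ref{sec_giant}, $(G,p_c)$ is $A$-mean-field and $n$ is large. The letters $c$ and $C$ denote positive constants depending only on $A$, which may change from line to line. Summing \eqref{a1} and \eqref{a2} over $y$ gives
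\begin{equation}\label{rows}
 n^{1/3}/A\le\chi\le\sum_yg(x,y)\le(An)^{1/3}.
\end{equation}
We write $d_S(u)$ for the number of neighbours of $u$ in $S$, and $\tau_s^W$ and $\chi_s^W(u)$ for the two-point function and the expected size of $\cC_u$ in the subgraph induced by $W$. For $\mu:V\to[0,\infty)$ we write $\mu(S)=\sum_{x\in S}\mu(x)$.

Call $\mu\ge0$ \emph{admissible} for $S$ if it is supported on $S$ and $g\mu\le1$ everywhere. The \emph{capacity} $\Cp(S)$ is the maximum of $\mu(S)$ over admissible $\mu$. It is increasing in $S$. Since $g(x,x)\ge1$, an admissible $\mu$ satisfies $\mu\le1$, so $\Cp(S)\le|S|$. For any non-zero $\mu\ge0$ supported on $S$ we have
\begin{equation}\label{energy}
 \Cp(S)\ge\frac{\mu(S)^2}{4A\,\mu^Tg\mu}.
\end{equation}
Indeed, restrict $\mu$ to the points where $g\mu\le2\mu^Tg\mu/\mu(S)$. At least half the mass remains, and by \eqref{a3} the restriction becomes admissible on dividing it by $2A\mu^Tg\mu/\mu(S)$. In particular,
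\begin{equation}\label{regular}
 \text{if $R\subseteq S$ and $g\one_R\le\alpha$ on $R$, then }\Cp(S)\ge|R|/(4A\alpha).
\end{equation}

Let $s\le p_c$, let $\mu$ be admissible for $S$, and let $z\notin S$. Splitting an open path from $S$ to $z$ at its last exit from $S$, the BK inequality and $\tau_s\mu\le1$ give
\begin{equation}\label{exit}
 \tau_s\mu(z)\le s\sum_{u\notin S}d_S(u)\tau_s^{V\setminus S}(u,z).
\end{equation}
Summing over $z\notin S$, with $\mu$ optimal,
\begin{equation}\label{exitsum}
 s\sum_{u\notin S}d_S(u)\chi_s^{V\setminus S}(u)\ge\chi_s\Cp(S)-|S|.
\end{equation}

The next lemma contains standard consequences of the triangle condition. We include a proof, following Aizenman and Newman~\cite{AN} and Hutchcroft~\cite{H22}, because our assumptions differ from the usual ones. The use of relative entropy comes from~\cite{DM,H22}.

\begin{lemma}\label{basic}
\textup{(i)} For $s\le p_c$ we have $\E_s\Cp(\cC_x)\ge\chi_s/(4A^2)$.

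\textup{(ii)} For $0\le\eps\le1/2$ and $k\ge1$,
\[
 \Pr_p(|\cC_x|\ge k)\le\E_p\min\{1,|\cC_x|/k\}\le C(\eps+k^{-1/2}).
\]

\textup{(iii)} For $1\le k\le cn^{2/3}$ we have $\Pr_{p_c}(|\cC_x|\ge k)\ge ck^{-1/2}$.
\end{lemma}

\begin{proof}
The tree-graph inequality gives
\[
 \E_s\bigl(\one_{\cC_x}^Tg\one_{\cC_x}\bigr)\le\sum_u\tau_s(x,u)g^3(u,u)\le A\chi_s,
\]
so (i) follows from \eqref{energy} and the Cauchy--Schwarz inequality.

By Russo's formula,
\[
 (1-s)\chi_s'=\E_s\sum_{u\notin\cC_x}d_{\cC_x}(u)\chi_s^{V\setminus\cC_x}(u).
\]
Hence \eqref{exitsum} and (i) give $s\chi_s'\ge\chi_s^2/(4A^2)-\chi_s$, which is at least $\chi_s^2/(8A^2)$ once $\chi_s\ge8A^2$. In the other direction, the BK inequality gives $\chi_s'\le r\chi_s^2$. Integrating these bounds from $s=(1-\delta)p_c$ to $p_c$, we get
\begin{equation}\label{gamma}
 \delta/(8A^2)\le1/\chi_s\le1/\chi+A\delta\qquad(0<\delta\le1).
\end{equation}

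For (ii) it suffices to bound $\Pr_p(|\cC_x|\ge k)$, and then integrate over $k$. We may assume that $\delta=\max\{\eps,k^{-1/2}\}\le1/2$. Put $s=(1-\delta)p_c$ and $s'=(1+\delta)p_c\ge p$, and explore $\cC_x$ one edge at a time. Under $\Pr_s$ we examine at most $r\chi_s$ edges on average. So the relative entropy of the exploration under $\Pr_s$ with respect to that under $\Pr_{s'}$ is at most
\[
 r\chi_s\frac{(s'-s)^2}{s'(1-s')}\le C\delta.
\]
Relative entropy bounds the squared Hellinger distance, so for $\cE=\{|\cC_x|\ge k\}$ we have $(\Pr_{s'}(\cE)^{1/2}-\Pr_s(\cE)^{1/2})^2\le C\delta$. As $\Pr_s(\cE)\le\chi_s/k\le C\delta$, this proves (ii).

For (iii), take $\delta=c_1k^{-1/2}$ and $s=(1-\delta)p_c$, where $c_1$ is a small constant and $k\le c_1^2n^{2/3}$. By \eqref{rows}, \eqref{gamma} and (ii), we have $\chi_s\ge c/\delta\ge2\E_s\min\{|\cC_x|,k\}$. The tree-graph inequality gives $\E_s|\cC_x|^2\le\chi_s^3$, so
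\[
 \chi_s/2\le\E_s\bigl(|\cC_x|\one_\cE\bigr)\le\chi_s^{3/2}\,\Pr_s(\cE)^{1/2}.
\]
Thus $\Pr_{p_c}(\cE)\ge\Pr_s(\cE)\ge1/(4\chi_s)\ge c\delta$.
\end{proof}

We now couple all edge probabilities in the usual way: the edges have independent uniform labels in $[0,1]$, and an edge is \emph{$s$-open} if its label is at most $s$. We call the components of $G[p_c]$ \emph{blocks}, and write $B_y$ for the block containing $y$. From here until the end of Section~\ref{sec_giant}, $\cC_y$ is the component of $y$ in $G[p]$. Set $\theta=1/(2A)$.

\begin{lemma}\label{expo}
For all vertices $x,y$ and all $k\ge1$,
\[
 \E\Bigl(\exp\bigl(\theta\,g\one_{B_y}(x)\bigr)\one(|B_y|\ge k)\Bigr)\le Ck^{-1/2}.
\]
\end{lemma}

\begin{proof}
Mark each vertex independently with probability $1/k$. Let $M$ be the probability that a given vertex is joined in $G[p_c]$ to a marked vertex, so $M\le Ck^{-1/2}$ by Lemma~\ref{basic}(ii). A block with at least $k$ vertices contains a mark with probability at least $1/2$. Writing $w=g(x,\cdot)$, it therefore suffices to prove that for all $m\ge0$,
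\begin{equation}\label{moments}
 \E\bigl(w(B_y)^m\,\one(B_y\text{ contains a mark})\bigr)\le(m+1)!\,A^mM.
\end{equation}

Suppose that $B_y$ contains a mark and the vertices $z_1,\dots,z_m$, not necessarily distinct. Take an open path $\gamma$ from $y$ to a mark, extend it to a spanning tree of $B_y$, and delete the edges of $\gamma$. This leaves a forest, each tree of which is rooted at a vertex of $\gamma$. An even number of points in a tree can always be joined in pairs by edge-disjoint paths: take a pairing of minimum total length. Apply this to the $z_i$ in each tree, adding the root when their number is odd.

We find that, after permuting the $z_i$, there are $j\le m$ and $u_1,\dots,u_j$ such that, with $u_0=y$, the following events occur disjointly:
\begin{itemize}
\item $u_{i-1}\lr u_i$ and $u_i\lr z_i$, for $1\le i\le j$;
\item $u_j$ is joined to a mark;
\item $z_{j+1}\lr z_{j+2}$, \dots, $z_{m-1}\lr z_m$.
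\end{itemize}
Apply the BK inequality, multiply by $\prod_iw(z_i)$, and sum over the vertices. Each pair in the last list contributes $w^T\tau w\le g^3(x,x)\le A$, and the connection to a mark contributes $M$. For $i=j,j-1,\dots,1$ in turn, the sum over $u_i$ and $z_i$ contributes at most $g^3(u_{i-1},x)\le A$. There are at most $(m+1)!$ choices for $j$ and the permutation, so \eqref{moments} follows.
\end{proof}

\begin{lemma}\label{seed}
\textup{(i)} Let $4\le k\le cn^{2/3}$. With probability at least $1-\exp(-cnk^{-3/2})$, at least $cnk^{-1/2}$ vertices lie in blocks with more than $k/2$ vertices.

\textup{(ii)} Let $1\le\omega\le n^{1/3}$. With probability at least $1-Ce^{-c\sqrt\omega}$, some block has capacity at least $n^{2/3}/\omega$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{th_zero} to $Z=\sum_y\varphi(|B_y|/k)$, with $M=Ck^{-1/2}$ and so $t_0=c/k$. By Lemma~\ref{basic}(iii), $\E Z\ge cnk^{-1/2}$. For $0\le t\le t_0/2$, \eqref{cauchy} gives
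\[
 \Pr(Z\le\E Z/2)\le\exp\bigl(t\E Z/2+\psi(-t)\bigr)\le\exp\bigl(-t\E Z/2+Ct^2n\sqrt k\bigr).
\]
Taking $t$ to be a small multiple of $1/k$ proves (i).

In (ii) we may assume that $\omega$ exceeds a large constant. Let $k=n^{2/3}/\sqrt\omega$ and $\alpha=\sqrt\omega/(16A)$, and call $y$ bad if $g\one_{B_y}(y)>\alpha$. By Lemma~\ref{expo}, the expected number of bad vertices in blocks with more than $k/2$ vertices is at most $Cnk^{-1/2}e^{-\theta\alpha}$. By (i) and Markov's inequality, with probability at least $1-Ce^{-c\sqrt\omega}$ at most half of the vertices in these blocks are bad. Then one of these blocks contains at least $k/4$ vertices that are not bad, and by \eqref{regular} its capacity is at least $k/(16A\alpha)=n^{2/3}/\omega$.
\end{proof}

\section{The capacity of a large component}\label{sec_cap}

From now on $0<\eps\le\eps_0$, where $\eps_0$ is small. Lemma~\ref{expo} describes blocks only, so we first show that a large component of $G[p]$ is made up mostly of large blocks. Let $k_*=\kappa\eps^{-2}$, where $\kappa=\kappa(A)<1$ is a small constant chosen below, and let $U$ be the union of the blocks with at least $k_*$ vertices.

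\begin{lemma}\label{mostly}
For $k\ge\eps^{-2}$,
\[
 \Pr\bigl(|\cC_x|\ge k\text{ and }|\cC_x\setminus U|\ge|\cC_x|/2\bigr)\le C\eps e^{-\eps^2k}.
\]
\end{lemma}

\begin{proof}
Explore $\cC_x$ one block at a time, starting with $B^1=B_x$. Having found $B^i$, reveal which edges from $B^i$ to vertices outside $B^1\cup\dots\cup B^i$ are $p$-open, and let $\xi_i$ be their number. If some $p$-open edge revealed so far leads out of $B^1\cup\dots\cup B^i$, choose one, and let $B^{i+1}$ be the block containing its other end. When the process stops, the blocks found partition $\cC_x$, and $\sum_i(\xi_i-1)\ge-1$.

Given the past, $B^i$ is the component of a given vertex in $p_c$-percolation on a subgraph of $G$, so $|B^i|$ is stochastically dominated by $|B_x|$. Given $B^i$ as well, $\xi_i$ is dominated by a binomial variable with $r|B^i|$ trials and success probability $(p-p_c)/(1-p_c)\le2\eps p_c$. So, with $b=4A\eps^2$, the conditional expectation of $e^{\eps\xi_i}$ is at most $e^{b|B^i|}$. If $4bk_*=16A\kappa\le1$, then by Lemma~\ref{basic}(ii) the conditional expectation, given the past, of
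\[
 \exp\Bigl(\eps(\xi_i-1)-b|B^i|+4b|B^i|\one(|B^i|<k_*)\Bigr)
\]
is at most $e^{-\eps}(1+8b\,\E\min\{|B_x|,k_*\})\le e^{-\eps}(1+C\sqrt\kappa\,\eps)$. Choose $\kappa$ so that this is at most $1$. Then the products of these variables form a supermartingale, and hence
\[
 \E\exp\bigl(4b|\cC_x\setminus U|-b|\cC_x|\bigr)\le e^\eps.
\]
The variable on the left is at least $1$ if $|\cC_x|<k_*$, and at least $e^{bk}$ on the event in the lemma. These two events are disjoint, so the probability of the second is at most
\[
 e^{-bk}\bigl(e^\eps-1+\Pr(|\cC_x|\ge k_*)\bigr)\le C\eps e^{-bk}.\qedhere
\]
\end{proof}

\begin{lemma}\label{bigcap}
Let $k\ge\eps^{-2}$, and let $\alpha\ge1$ satisfy $\eps\min\{\sqrt k,n^{1/3}\}\le\alpha\le\eps^2k$. Then
\[
 \Pr\bigl(|\cC_x|\ge k\text{ and }\Cp(\cC_x)<ck/\alpha\bigr)\le C\eps e^{-\alpha}.
\]
\end{lemma}

\begin{proof}
For a vertex $y$, define $w_y(z)=g(y,z)\one(g(y,z)\ge1/k)$. The support of $w_y$ has capacity at most $k$, since any $\mu$ admissible for it satisfies $\mu(V)/k\le g\mu(y)\le1$. Also $w_y^Tgw_y\le A$, so \eqref{energy} gives $w_y(V)\le2A\sqrt k$. Together with \eqref{rows}, this shows that
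\[
 w_y(V)\le C\alpha/\eps.
\]

Let $\eta(S)=(e^{\theta w_y(S)}-1)\one(|S|\ge k_*)$, and let $m=\E\sum_B\eta(B)$, where the sum is over all blocks. Using $e^u-1\le ue^u$ and Lemma~\ref{expo},
\[
 m\le\theta\sum_zw_y(z)\,\E\bigl(e^{\theta w_y(B_z)}\one(|B_z|\ge k_*)\bigr)\le C\eps\,w_y(V)\le C\alpha.
\]
Since $\eta$ is superadditive on disjoint sets, the quantity corresponding to $m$ in any subgraph of $G$ is at most $m$. Given that certain sets are blocks, the remaining blocks are those of percolation on the rest of $G$. So, by induction on $j$, the sum of $\eta(B^1)\cdots\eta(B^j)$ over ordered $j$-tuples of distinct blocks has expectation at most $m^j$. Therefore
\[
 \E e^{\theta w_y(U)}=\E\prod_B(1+\eta(B))\le e^m\le e^{C\alpha}.
\]
Given $B_y$, the set $U\setminus B_y$ is stochastically dominated by $U$. So Lemma~\ref{expo} gives
\[
 \E\bigl(e^{\theta w_y(U)}\one(y\in U)\bigr)\le C\eps e^{C\alpha}.
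\]
Call $y$ \emph{crowded} if $y\in U$ and $w_y(U)>C_1\alpha$. For a large enough constant $C_1$, each vertex is crowded with probability at most $C\eps e^{-\alpha}$.

The number of vertices in components of which at least a quarter is crowded is at most four times the number of crowded vertices. By transitivity, $\cC_x$ is such a component with probability at most $4C\eps e^{-\alpha}$. Suppose that it is not, that $|\cC_x|\ge k$, and that the event in Lemma~\ref{mostly} fails. Then $\cC_x\cap U$ contains a set $R$ of $\lceil k/4\rceil$ vertices, none of them crowded. For $y\in R$ we have
\[
 g\one_R(y)\le w_y(U)+|R|/k\le C_1\alpha+1,
\]
so $\Cp(\cC_x)\ge ck/\alpha$ by \eqref{regular}. Since $\alpha\le\eps^2k$, the result follows.
\end{proof}

\section{The other components}\label{sec_other}

We next show that a single block of large capacity absorbs nearly all components of large capacity. For a set $B$ that is a block with positive probability, let $\Pr_B$ be the law of the labels conditional on $B$ being a block. Under $\Pr_B$, the labels of the edges not inside $B$ are independent of each other and of those inside $B$. They are uniform on $(p_c,1]$ for edges with one end in $B$, and on $[0,1]$ for the others. We write $e(S,K)$ for the number of edges of $G$ between disjoint sets $S$ and $K$.

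\begin{lemma}\label{absorb}
Let $k,h>0$, and set $Q=h\Cp(B)n^{-2/3}/A$. If $\eps^2Q\ge16$, then the event
\[
 \cE=\{\cC_x\cap B=\emptyset,\ |\cC_x|\ge k,\ \Cp(\cC_x)\ge h\}
\]
satisfies $\Pr_B(\cE)\le e^{-\eps^2Q/16}\,\Pr(|\cC_x|\ge k)$.
\end{lemma}

\begin{proof}
Fix a set $S$ disjoint from $B$ with $\Cp(S)\ge h$. We start with a deterministic inequality. Let $K\supseteq B$ be disjoint from $S$, and put $W=V\setminus(S\cup K)$. On a path from $a\in S$ to $b\in B$, let $v$ be the first vertex in $K$, and let $a'$ be the last vertex in $S$ before $v$. All vertices between these two lie in $W$, so by the BK inequality
\[
 \tau(a,b)\le\sum_{a'\in S,\,v\in K}\tau(a,a')\Bigl(p_c\one(a'\sim v)+p_c^2\!\!\sum_{\substack{y,u\in W\\ y\sim a',\,u\sim v}}\!\!\tau^W(y,u)\Bigr)\tau(v,b),
\]
where $\tau^W=\tau^W_{p_c}$. Multiply by $\mu(a)\nu(b)$, where $\mu$ and $\nu$ attain the capacities of $S$ and $B$, and sum over $a$ and $b$. Using \eqref{a1} on the left, and $\tau\mu\le1$ and $\tau\nu\le1$ on the right, we obtain
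\begin{equation}\label{two}
 Q\le p_c\,e(S,K)+p_c^2\sum_{y,u\in W}d_S(y)\tau^W(y,u)d_K(u).
\end{equation}

Let $p_1=(1+\eps/2)p_c$. For $p_c\le s\le p_1$, let $K_s$ be the set of vertices joined to $B$ by $s$-open paths that avoid $S$, let $W_s=V\setminus(S\cup K_s)$, and set
\[
 f(s)=\E_B\,e(S,K_s)=\sum_{y\notin S}d_S(y)\Pr_B(y\in K_s).
\]
Under $\Pr_B$, each edge that is not inside $B$ and is closed at time $s$ opens at rate $1/(1-s)$. Moreover, given $K_s$, the edges inside $W_s$ are $s$-open independently with probability $s$. So Russo's formula gives
\[
 (1-s)f'(s)=\E_B\sum_{y,u\in W_s}d_S(y)\tau_s^{W_s}(y,u)d_{K_s}(u).
\]
As $s\ge p_c$, \eqref{two} shows that $Q\le p_cf(s)+p_c^2f'(s)$. The function $f$ is non-negative and increasing, so integrating over $[p_c,p_1]$ gives $Q\eps p_c/2\le2p_c^2f(p_1)$. In other words,
\begin{equation}\label{touch}
 f(p_1)\ge2a_0,\quad\text{where }a_0=\eps Q/(8p_c).
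\end{equation}

Now let $K$ be the component of $G[p_1]$ containing $B$, and on $\cE$ put $T=e(\cC_x,K)$. If $\cC_x=S$, where $S$ is disjoint from $B$, then $K$ is the set $K_{p_1}$ above. That set depends only on edges with no end in $S$, so it is independent of the event $\{\cC_x=S\}$. Hence \eqref{touch} gives $\E_B(T\one_\cE)\ge2a_0\Pr_B(\cE)$, and so
\begin{equation}\label{lowerT}
 a_0\Pr_B(\cE)\le\E_B\bigl(T\one(T>a_0)\one_\cE\bigr).
\end{equation}

To bound the right-hand side, reveal $K$ first. If $x\in K$ then $\cE$ fails. Otherwise, reveal the $p$-open component $\cC'$ of $x$ in the graph $G-K$; its size is stochastically dominated by the unconditional law of $|\cC_x|$. Given $K$ and $\cC'$, the $T'=e(\cC',K)$ edges between them are $p$-open independently with probability
\[
 q=(p-p_1)/(1-p_1)\ge\eps p_c/2.
\]
For $\cE$ to hold they must all be closed, and then $\cC_x=\cC'$ and $T=T'$. Now $qa_0\ge\eps^2Q/16\ge1$, so $u\mapsto ue^{-qu}$ is decreasing for $u\ge a_0$. Hence the right-hand side of \eqref{lowerT} is at most $a_0e^{-qa_0}\Pr(|\cC_x|\ge k)$, as required.
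\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_other}]
Let $k=\la\eps^{-2}$. We may assume that $k\le n$ and, by Lemma~\ref{basic}(ii), that $\la$ exceeds a large constant. Put $\omega=\la^{1/3}$, and call a block a \emph{seed} if its capacity is at least $n^{2/3}/\omega$. A seed has at least $n^{2/3}/\omega$ vertices, so by Lemma~\ref{basic}(ii) the expected number of seeds is at most $C\omega^{3/2}$.

Call $x$ \emph{stray} if $|\cC_x|\ge k$, and either there is no seed or some seed is disjoint from $\cC_x$. Among the components with at least $k$ vertices, at most one does not consist of stray vertices. So $N(k)$ is at most the number of stray vertices. There are three ways for $x$ to be stray.

Firstly, there may be no seed. This is a decreasing event, since capacity is monotone. By Harris's inequality and Lemmas~\ref{basic}(ii) and~\ref{seed}(ii), the probability that it holds and $|\cC_x|\ge k$ is at most $C\eps\exp(-c\la^{1/6})$.

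Secondly, we may have $|\cC_x|\ge k$ but $\Cp(\cC_x)<h$, where $h=c\sqrt\la\,\eps^{-2}$. By Lemma~\ref{bigcap} with $\alpha=\sqrt\la$, this has probability at most $C\eps e^{-\sqrt\la}$.

Finally, the event in Lemma~\ref{absorb} may hold for some seed $B$. Here $\eps^2Q\ge c\sqrt\la/\omega=c\la^{1/6}$. Multiplying the bound of that lemma by the probability that $B$ is a block, and summing over all $B$ with $\Cp(B)\ge n^{2/3}/\omega$, we obtain at most $C\omega^{3/2}\eps\exp(-c\la^{1/6})$.

Adding the three bounds and summing over $x$ gives the estimate for $\E N(k)$. The bound on $L_2$ follows, since $L_2\ge k$ implies $N(k)\ge k$.
\end{proof}

\section{The giant component}\label{sec_giant}

\begin{proof}[Proof of Theorem~\ref{th_main}]
We take $\La_0$ large. For $j\ge0$, set
\[
 k_j=2^j\eps^{-2}\quad\text{and}\quad Z_j=\sum_x\varphi(|\cC_x|/k_j).
\]
By Lemma~\ref{basic}(ii), Theorem~\ref{th_zero} applies at scale $k_j$ with $M=C\eps$, and gives a disc of radius
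\[
 t_j=c\,4^{-j}\eps^2.
\]
In particular $\E Z_j\le C\eps n$, and $\Var Z_0\le Cn/\eps$ by \eqref{cauchy}. Also $\E e^{t_0Z_0}\le e^{C\La}$, so
\begin{equation}\label{Z0}
 \Pr(Z_0\ge u\eps n)\le e^{-cu\La}\quad\text{for $u\ge C$}.
\end{equation}
It follows that $\E Z_0^2=O((\eps n)^2)$ and $\E Z_0^3=O((\eps n)^3)$.

\medskip\noindent\emph{Replacing $L_1$ by a smooth count.}
Let $J$ be the least integer with $2^J\ge C_1(\log\La)^6$, where $C_1$ is a large constant, and write $Z=Z_J$ and $N=N(k_J/2)$. Since $n^{2/3}=\eps^{-2}\La^{2/3}$, we may apply Lemma~\ref{seed}(i) with $k=2k_J$ to obtain
\begin{equation}\label{L1big}
 \Pr(L_1<k_J)\le e^{-\sqrt\La}.
\end{equation}
By Theorem~\ref{th_other}, $\E N\le\eps n\La^{-10}$. As $N\le Z_0$, we have
\[
 \E N^2\le(\E N\cdot\E Z_0^3)^{1/2}\le C(\eps n)^2\La^{-5}=C\La^{-4}n/\eps.
\]
Now $|L_1-Z|\le k_J\one(L_1<k_J)+N$, and $N$ is either zero or at least $k_J/2$. Hence
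\begin{equation}\label{close}
 \E(L_1-Z)^2\le C\La^{-4}n/\eps\quad\text{and}\quad\Pr(L_1\ne Z)\le C\La^{-9}.
\end{equation}

\medskip\noindent\emph{The mean.}
The upper bound on $\E L_1$ follows from \eqref{close}. For the lower bound, let $\la$ be a large constant. Then Lemma~\ref{basic}(iii) and Theorem~\ref{th_other} give
\[
 \E L_1\ge n\Pr(|\cC_x|\ge\la\eps^{-2})-\E N(\la\eps^{-2})\ge\eps n\bigl(c\la^{-1/2}-Ce^{-c\la^{1/6}}\bigr)\ge c\eps n.
\]

\medskip\noindent\emph{The upper bound on the variance.}
For $1\le j\le J$, let $Y_j=Z_{j-1}-Z_j\ge0$. This variable is of the type considered in Theorem~\ref{th_zero}, with scale $k_j$ and cut-off $\varphi(2u)-\varphi(u)$. Let $\psi_j(t)=\log\E e^{tY_j}$. We have $Y_j\le N(k_j/4)+k_j\one(L_1<k_j)$, so Theorem~\ref{th_other} and \eqref{L1big} give
\[
 \E Y_j\le C\eps n\delta_j^2,\quad\text{where }\delta_j=\exp(-c2^{j/6}).
\]
(For $j=1$ this is simply the bound $\E Z_0\le C\eps n$.) Since $Y_j\ge0$, the derivative $\psi_j'$ is non-negative on the real axis. Taking $t=\delta_jt_j/2$, Taylor's theorem and \eqref{cauchy} give
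\[
 0\le\psi_j'(-t)\le\E Y_j-t\Var Y_j+C\eps n\delta_j^2.
\]
Thus $\Var Y_j\le C4^j\delta_jn/\eps$. As $Z=Z_0-\sum_jY_j$ and $\sum_j2^j\delta_j^{1/2}$ converges, the triangle inequality in $L^2$ gives $\Var Z\le Cn/\eps$. By \eqref{close}, the same holds for $L_1$.

\medskip\noindent\emph{The lower bound on the variance.}
Let $m$ be a median of $L_1$. Then $|m-\E L_1|\le\sqrt{\Var L_1}$, so $m=\Theta(\eps n)$. As in the inequality of O'Donnell and Servedio~\cite{OS}, we apply the Cauchy--Schwarz inequality to the derivative in $p$, using only the edges seen by an exploration. Holding $m$ fixed, put
\[
 Y=(|\cC_x|-m)_+\quad\text{and}\quad X=\sum_e\bigl(\one(e\text{ is $p$-open})-p\bigr),
\]
where the sum is over the edges with at least one end in $\cC_x$. Note that
\[
 \E|\cC_x|\le\E\min\{|\cC_x|,k_0\}+\E Z_0^2/n\le C\eps^2n.
\]
If we explore $\cC_x$ edge by edge, then $X$ is the final value of a martingale, so $\E X^2\le rp\,\E|\cC_x|\le C\eps^2n$. Differentiating the probability of each outcome of the exploration shows that $\E(XY)=p(1-p)\frac{\dd}{\dd p}\E Y$. By Russo's formula and \eqref{exitsum}, it follows that
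\begin{align*}
 \E(XY)&\ge p\,\E\Bigl(\one(|\cC_x|\ge m)\sum_{u\notin\cC_x}d_{\cC_x}(u)\chi_p^{V\setminus\cC_x}(u)\Bigr)\\
 &\ge\chi\,\E\bigl(\one(|\cC_x|\ge m)\Cp(\cC_x)\bigr)-\E|\cC_x|.
\end{align*}
We have $\Pr(|\cC_x|\ge m)\ge m/(2n)\ge c\eps$. By Lemma~\ref{bigcap} with $k=m$ and $\alpha=\La^{1/3}$, with probability at least $c\eps$ we have both $|\cC_x|\ge m$ and $\Cp(\cC_x)\ge cn^{2/3}$. Since $\chi\ge n^{1/3}/A$ and $\eps_0$ is small, this gives $\E(XY)\ge c\eps n$. Hence $\E Y^2\ge cn$, that is,
\begin{equation}\label{third}
 \E\sum_iL_i(L_i-m)_+^2=n\,\E Y^2\ge cn^2.
\end{equation}

By Theorem~\ref{th_other}, the terms with $i\ge2$ contribute at most
\[
 \sum_{j\ge0}(2^{j+1}m)^2\,\E N(2^jm)\le C(\eps n)^3e^{-c\La^{1/6}}=Cn^2\La e^{-c\La^{1/6}}.
\]
Let $C_2$ be a large constant. When $L_1\ge C_2\eps n$ we have $L_1\le Z_0$, so by \eqref{Z0} this event contributes at most $Cn^2\La e^{-c\La}$ to the term $i=1$. For large $\La$, both quantities are negligible in \eqref{third}. Therefore $C_2\eps n\,\E(L_1-m)^2\ge cn^2$. Since $\E(L_1-m)^2\le2\Var L_1$, we conclude that $\Var L_1\ge cn/\eps$.

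\medskip\noindent\emph{Normality.}
By \eqref{close} and the bounds just proved, $\sigma^2=\Var Z$ has order $n/\eps$. Let $u_0=c\,16^{-J}\sqrt\La$, with $c$ small, so that $u_0/\sigma\le t_J/2$. By \eqref{cauchy}, for real $u$ with $|u|\le u_0$ we have
\[
 \E e^{iu(Z-\E Z)/\sigma}=e^{-u^2/2+R(u)},
\]
where
\[
 |R(u)|\le\frac{C\eps n|u|^3}{t_J^2\sigma^3}\le\frac{C\,16^J|u|^3}{\sqrt\La}\le\frac{|u|^3}{4u_0}\le\frac{u^2}4.
\]
So this characteristic function is within $|u|^3e^{-u^2/4}/u_0$ of $e^{-u^2/2}$. By Esseen's smoothing inequality~\cite[Section XVI.3]{Fel}, the distribution function of $(Z-\E Z)/\sigma$ is uniformly within $C/u_0\le C(\log\La)^{24}/\sqrt\La$ of $\Phi$. Finally, by \eqref{close}, $L_1$ and $Z$ are equal outside an event of probability $O(\La^{-9})$, and their means and standard deviations differ by $O(\sigma\La^{-2})$. This proves \eqref{BE}.
\end{proof}

\section{Verifying the assumptions}\label{sec_ex}

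Corollary~\ref{cor} follows from Theorems~\ref{th_main} and~\ref{th_other} and the two lemmas below.

\begin{lemma}
High-dimensional tori are $A$-mean-field, for some constant $A$ and all large $n$.
\end{lemma}

\begin{proof}
Write $\|x-y\|$ for the sup-norm distance on the torus. Hutchcroft, Michta and Slade~\cite[Theorem 1.3 and Corollary 1.4]{HMS} proved that, for these tori and all large $n$,
\begin{equation}\label{plateau}
 \tau(x,y)=\Theta\bigl((1+\|x-y\|)^{2-d}+n^{-2/3}\bigr)
\end{equation}
uniformly in $x$ and $y$. This gives \eqref{a1}. The degree is constant, and $p_c\le1/2$ since the lattice contains $\ZZ^2$.

Take $g=\tau$. Since $d>6$, \eqref{plateau} shows that $\sum_y\tau(x,y)^{3/2}=O(1)$, and \eqref{a2} follows from Young's convolution inequality. For \eqref{a3}, given $z$, let $y$ be a point of $\supp\mu$ closest to $z$. For all $u\in\supp\mu$ we have $\|y-u\|\le2\|z-u\|$, and so $\tau(z,u)\le C\tau(y,u)$. Hence $\tau\mu(z)\le C\tau\mu(y)$.
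\end{proof}

\begin{lemma}
Graphs satisfying the random walk conditions are $A$-mean-field, for some constant $A$ and all large $n$.
\end{lemma}

\begin{proof}
By \eqref{rw}, $rp_c\to1$. Let $H=\sum_{i=0}^tP_i$, and let $N_i$ be the matrix counting non-backtracking walks of length $i$, so that $N_i=r(r-1)^{i-1}P_i$ for $i\ge1$. We start with a bound in the style of~\cite{HN}. An open path either has length at most $t$, or can be split both after $t$ steps and after $t+1$ steps. Applying the BK inequality to the two splittings and averaging, \eqref{rw} gives
\begin{equation}\label{unif}
 \tau_s(x,y)\le2H(x,y)+(1+o(1))\chi_s/n\qquad\text{for $s\le p_c$}.
\end{equation}

Put $\beta=(1-n^{-1/3})/(r-1)$ and $\Gamma=\sum_{i\ge0}\beta^iN_i$. The usual recurrence for the $N_i$ gives
\[
 \bigl((1+(r-1)\beta^2)I-\beta N_1\bigr)\Gamma=(1-\beta^2)I.
\]
Since $1+(r-1)\beta^2>r\beta$, it follows that $\Gamma\mu$ attains its maximum on $\supp\mu$, for every non-zero $\mu\ge0$. So $g(x,y)=C(\Gamma(x,y)+n^{-2/3})$ satisfies \eqref{a3}. As $t=o(n^{1/3})$, we have $\Gamma\ge H/2$ entrywise, so $g\ge\tau$ by \eqref{unif} if $C$ is large.

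For $i\ge t$ we have $N_i\le N_{i-t}N_t$ and $N_{i+1}\le N_{i-t}N_{t+1}$, so all entries of $P_i$ are $O(1/n)$. Hence $g(x,y)=O(H(x,y)+n^{-2/3})$. The rows and columns of $H$ sum to $t+1=o(n^{1/3})$, so \eqref{a2} follows from the last condition in \eqref{rw}.

It remains to prove \eqref{a1}. Note that \eqref{exit}, \eqref{gamma} and Lemma~\ref{basic}(i) were derived without using it. Fix $x$ and $z$, and let $(1-n^{-1/3})p_c\le s\le p_c$, so that $\chi_s\ge cn^{1/3}$ by \eqref{gamma}. Let
\[
 D=\{u:\tau_s(u,z)<\chi_s/(2n)\}.
\]
Since $\sum_u\tau_s(u,z)=\chi_s$ and $t=o(\chi_s)$, \eqref{unif} forces $|D|=o(n)$. Using \eqref{unif} again, $\sum_{u\in D}\tau_s(x,u)=o(\chi_s)$.

Working under $\Pr_s$, let $\mu$ attain the capacity of $\cC_x$. Since $\mu\le\one_{\cC_x}$, Lemma~\ref{basic}(i) gives $\E_s\mu(V\setminus D)\ge c\chi_s$. Hence
\[
 \E_s\,\tau_s\mu(z)\ge c\chi_s^2/n\ge cn^{-1/3}.
\]
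By Russo's formula and \eqref{exit}, and since $\tau_s\mu\le1$,
\[
 s\frac{\dd}{\dd s}\tau_s(x,z)\ge\E_s\bigl(\one(z\notin\cC_x)\,\tau_s\mu(z)\bigr)\ge cn^{-1/3}-\tau(x,z).
\]
Either $\tau(x,z)\ge cn^{-1/3}/2$, or integrating over our range of $s$ gives $\tau(x,z)\ge cn^{-2/3}/2$. In both cases \eqref{a1} holds.
\end{proof}

\end{document}
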